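\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[left=3cm, right=3cm, top=2cm, bottom=2cm]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pre}{\operatorname{pre}}
\newcommand{\Ex}{\mathbb{E}}

\title{Edge Fault Tolerant Spanners at the Moore Bound,\\ Uniformly in the Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For all $k \ge 3$ and $f \ge 1$, every weighted $n$-node graph has an $f$ edge fault tolerant $(2k-1)$-spanner on $O(f^{1/2-1/(2k)} n^{1+1/k} + fn)$ edges, where the hidden constant is absolute.
The construction takes deterministic polynomial time.
An asymptotically better bound, in any regime of $n$, $k$ and $f \le n$, would improve the Moore bound for high-girth graphs.
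\end{abstract}

\section{Introduction}

We study how many edges a graph must keep in order to approximate its distances when some of its edges may fail.
Graphs are simple and undirected, with positive edge weights.

\begin{definition} [Spanners \cite{PS89}]
A spanning subgraph $H$ of $G = (V,E,w)$ is a \emph{$t$-spanner} if every pair of nodes satisfies $\dist_H(u,v) \le t \cdot \dist_G(u,v)$.
We call $t$ the \emph{stretch}.
\end{definition}

\noindent Write $b(n,t)$ for the largest size of an $n$-node graph with no cycle of length $\le t$.
Alth\"{o}fer et al.\ \cite{ADDJS93} showed that the worst-case size of a $(2k-1)$-spanner is $b(n,2k)$.
The \emph{Moore bound} gives $b(n,2k) = O(n^{1+1/k})$ with an absolute constant, and the girth conjecture of Erd\H{o}s \cite{girth} asserts that this is tight for each $k$.
Failures were introduced to the problem, for general graphs, by Chechik et al.\ \cite{CLPR10}.

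\begin{definition} [Fault Tolerant Spanners]
We call $H \subseteq G$ an \emph{$f$ Edge Fault Tolerant ($f$-EFT)} $t$-spanner if deleting the same $\le f$ edges from both graphs always leaves a $t$-spanner of what remains of $G$.
Deleting nodes instead defines \emph{Vertex Fault Tolerant (VFT)} spanners.
\end{definition}

Bodwin and Patel \cite{BP19} proved that the fault tolerant greedy algorithm, in either model, returns a $(2k-1)$-spanner of size
$$O\left(f^2 \cdot b(n/f, 2k)\right) = O\left(f^{1-1/k} n^{1+1/k}\right).$$
This has no hidden dependence on $k$, and it settles the VFT problem.
For edge faults and $k \ge 3$, they asked whether the upper bound can be brought down to meet the lower bound
\begin{equation} \label{eq:lower}
\Omega\left(f \cdot b\left(n/\sqrt{f}, 2k\right) + fn\right) \qquad (f \le n).
\end{equation}
The first term, from \cite{BDPW18}, comes from replacing each node of a high-girth graph by $\lfloor \sqrt{f} \rfloor$ copies and each edge by a biclique.
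The second holds because a graph of maximum degree $f$ is its own only $f$-EFT spanner.
The closest earlier result is by Bodwin, Dinitz, and Robelle \cite{BDR22}, who bounded the size of the greedy spanner by
$$O\left(k^2 f^{1/2-1/(2k)} n^{1+1/k} + kfn\right) \ \text{ for odd } k, \qquad O\left(k^2 f^{1/2} n^{1+1/k} + kfn\right) \ \text{ for even } k.$$
Their polynomial time version has $k^{5/2}$ and $k^2$ in place of $k^2$ and $k$.
(See \cite{BL26} for a recent account of this and other fault models.)
Thus both terms carry extra factors of $k$, and there is a further factor of $f^{1/(2k)}$ for even $k$.
We remove all of these factors.

\begin{theorem} [Main Result] \label{thm:main}
For all integers $k \ge 3$ and $f \ge 1$, every $n$-node graph has an $f$-EFT $(2k-1)$-spanner $H$ with
$$|E(H)| = O\left(f^{1/2 - 1/(2k)}\, n^{1+1/k} + fn\right).$$
The hidden constant is independent of $n$, $k$, $f$ and the weights, and $H$ can be computed in deterministic polynomial time.
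\end{theorem}

This is exactly the expression in (\ref{eq:lower}) with the Moore bound substituted for $b$.
So a superconstant improvement along any sequence of parameters with $f \le n$, including one in which $k$ grows with $n$, would be a superconstant improvement to the Moore bound.
The theorem also refutes, for even $k \ge 4$, the conjecture of \cite{BDR22} that $\Omega(f^{1/2} n^{1+1/k})$ edges are needed.
The hypothesis $k \ge 3$ is necessary, since the answer for $k=2$ is $\Theta(f^{1/2} n^{3/2})$ \cite{BDPW18}.

Uniformity in $k$ has an unconditionally optimal consequence.
The term $fn$ dominates once $n \le f^{(k+1)/2}$, so taking $k = \max\{3, \lceil 2\log_f n \rceil - 1\}$ gives:

\begin{corollary} \label{cor:linear}
For $2 \le f \le n$, every $n$-node graph has an $f$-EFT spanner with $O(fn)$ edges and stretch at most $\max\{5, 4 \log_f n\}$.
\end{corollary}

\noindent Here $\Omega(fn)$ edges are needed for any finite stretch.
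At this size, stretch $\Omega(\log_f n)$ is also needed, by (\ref{eq:lower}) and the standard probabilistic bound $b(n,2k) = \Omega(n^{1+1/(2k)})$.
By comparison, the corollary of \cite{BP19} reaches size $O(fn)$ only at stretch $\Omega(\log(n/f))$, and the bounds of \cite{BDR22} never fall below $kfn$.

Our proof does not use blocking sets or the fault tolerant greedy algorithm.
We reduce to a problem without faults, in which a few edges are allowed to have unbounded stretch.
The reduction is a variant of the method of \cite{CLPR10}, which takes $f+1$ edge-disjoint spanners.
A related relaxation, which exempts a fraction of all node pairs, was studied by Chan, Dinitz, and Gupta \cite{CDG06}, and we borrow their word \emph{slack}.
To solve the relaxed problem we combine the bunches of Thorup and Zwick \cite{TZ05}, the cluster sampling and joining of Baswana and Sen \cite{BS07}, and ball growing \cite{Awerbuch85, PS89}.
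We avoid factors of $k$ by building clusters of radius about $k/2$ in a single step.
The edges that fail to be clustered can then be handled with stretch to spare, and this spare stretch pays for the edge weights.

\section{Proof of Main Result}

All hidden constants below are absolute, and ``find'' means find in deterministic polynomial time.

\begin{definition} [Slack]
An edge set $S$ \emph{$t$-spans} an edge $(u,v)$ if $\dist_S(u,v) \le t \cdot w(u,v)$.
We call $S \subseteq E(G)$ a \emph{$t$-spanner with slack $\ell$} if it $t$-spans all but at most $\ell$ edges of $G$.
\end{definition}

\begin{lemma} \label{lem:reduction}
Suppose that in every subgraph of $G$ we can find a $t$-spanner with slack $\ell$ and at most $s$ edges.
Then we can find an $f$-EFT $t$-spanner of $G$ with at most $(2f+1)s + 2\ell$ edges.
\end{lemma}
\begin{proof}
Let $G_1 := G$.
For $r = 1, \dots, 2f+1$, find such a spanner $S_r$ in $G_r$ and let $G_{r+1} := G_r \setminus S_r$.
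An edge of $G_r$ is \emph{missed} in round $r$ if $S_r$ does not $t$-span it.
Let $H$ consist of all the sets $S_r$, together with the edges missed in at least $f+1$ rounds.
There are at most $(2f+1)\ell/(f+1) \le 2\ell$ edges of the latter kind.

An edge outside $H$ belongs to every $G_r$ and is missed at most $f$ times, so it is $t$-spanned by at least $f+1$ of the disjoint sets $S_r$.
Any set $F$ of $\le f$ edges avoids one of these.
Hence $H \setminus F$ $t$-spans every edge of $G \setminus F$, and summing along shortest paths completes the proof.
\end{proof}

We build spanners with slack by \emph{keeping} some edges and \emph{discarding} others.
Discarded edges are charged to the slack, and every other edge must be spanned by the kept ones.

We will repeatedly use the following form of sampling.
Let $C$ contain each node of some ground set independently with probability $1/q$, for an integer $q \ge 1$.
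A \emph{cost} is a nonnegative integer combination of polynomially many indicators of events of the form ``$I \subseteq C$ and $J \cap C = \emptyset$.''
For a list $L$ of distinct nodes of the ground set, let $\pre(L)$ be the set of entries that come before the first member of $C$, or all entries if $L$ has no member of $C$.
Then $|\pre(L)|$ is a cost, and
$$\Ex\left[|\pre(L)|\right] \le \sum_{i \ge 1} (1-1/q)^i < q.$$

\begin{lemma} \label{lem:sample}
Given two costs $X, Y$, we can find an outcome of $C$ with $X \le 2\Ex[X]$ and $Y \le 2\Ex[Y]$.
\end{lemma}
\begin{proof}
Apply the method of conditional expectations to $X/\Ex[X] + Y/\Ex[Y]$, omitting any cost of expectation $0$.
The conditional probability of each event involved is an explicit product.
\end{proof}

The main step is to bring almost every edge near a small set of roots, or else to span it.
Fix integers $d, \lambda \ge 1$ and $h \ge 0$.
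For a set of \emph{roots} $A \subseteq V$, let
$$\rho(v) := \dist_G(v, A) \in [0, \infty], \qquad B(v) := \{x \in V \mid \dist_G(v,x) < \rho(v)\}.$$
Note that $\rho(u) \le \rho(v) + w(u,v)$ for each edge $(u,v)$.
If $L_v$ lists all nodes by increasing distance from $v$ and $A$ is the sampled set, then $B(v) \subseteq \pre(L_v)$.
So by Lemma \ref{lem:sample} with $q = d\lambda^h$, we can find $A$ with
\begin{equation} \label{eq:roots}
|A| \le \frac{2n}{d\lambda^h} \qquad \text{and} \qquad \sum_{v \in V} |B(v)| \le 2nd\lambda^h.
\end{equation}
Fix this set $A$ for the next two lemmas.

\begin{definition} [Edge Types]
An edge $(u,v)$ is \emph{$j$-close to $A$} if $\max\{\rho(u), \rho(v)\} \le j \cdot w(u,v)$.
For $h \ge 1$, it is \emph{short} if $\min\{\rho(u), \rho(v)\} \ge 6h \cdot w(u,v)$, and it is \emph{medium} if it is neither short nor $(2h+1)$-close to $A$.
\end{definition}

\begin{lemma} \label{lem:short}
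For $h \ge 1$, we can find $O(n + n\lambda/d)$ edges that $(6h+3)$-span all but $O(nd)$ of the short edges.
\end{lemma}
\begin{proof}
First observe that a nonempty walk of at most $3h$ short edges from a node $x$ ends in $B(x)$.
This is clear if $\rho(x) = \infty$.
Otherwise $\rho(x) > 0$, and $\rho$ grows by a factor of at most $1 + 1/(6h)$ along each short edge.
So the walk has weight at most
$$\frac{\rho(x)}{6h} \sum_{i=0}^{3h-1} \left(1 + \frac{1}{6h}\right)^i \le \left(e^{1/2} - 1\right) \rho(x) < \rho(x).$$

Let $L_v$ list $v$ itself, followed by its neighbors along short edges in order of increasing edge weight.
Sample a set $C \subseteq V$ of \emph{centers} with $q = d$, and define
$$\beta(x) := 1 + \left|C \cap (B(x) \setminus \{x\})\right|, \qquad X := \sum_{v \in V} |\pre(L_v)|, \qquad Y := \sum_{x \in C} \left(\lambda^h + \beta(x)\right).$$
Both $X$ and $Y$ are costs.
We have $\Ex[X] \le nd$, and by (\ref{eq:roots}),
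$$\Ex[Y] \le \frac{n(\lambda^h + 1)}{d} + \frac{1}{d^2} \sum_{x \in V} |B(x)| \le \frac{4n\lambda^h}{d}.$$
Fix $C$ by Lemma \ref{lem:sample}.
Let $c(v)$ be the first center in $L_v$, if there is one, and keep the edge $(v, c(v))$ when $c(v) \ne v$.
Discard the short edges from each $v$ to $\pre(L_v)$; there are at most $2nd$ of these.
For each surviving short edge $(u,v)$, both $c(u)$ and $c(v)$ exist, and the edges $(u,c(u))$ and $(v,c(v))$, where present, weigh at most $w(u,v)$.

Now build an unweighted graph $K$ on $C$, starting with no edges.
Scan the surviving short edges $(u,v)$ by increasing weight.
If currently $\dist_K(c(u), c(v)) \ge 2h$, keep $(u,v)$ and add $(c(u), c(v))$ to $K$.
Each edge of $K$ thus stands for a walk of at most three kept short edges.
If a scanned edge is not kept, then its endpoints are joined by at most $3(2h-1) + 2 = 6h-1$ kept edges, none heavier than itself.
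This proves the stretch bound.

It remains to bound $|E(K)|$.
The graph $K$ has girth $> 2h$, and by our first observation, at most $\beta(x)$ nodes lie within distance $h$ of $x$ in $K$.
We claim that every nonempty subgraph $K'$ of $K$ has a node $x$ of degree at most $1 + \beta(x)^{1/h}$.
If not, let $x_0$ minimize $\beta$ over $K'$.
All degrees in $K'$ then exceed $1 + \beta(x_0)^{1/h}$, so more than $\beta(x_0)$ non-backtracking walks of length $h$ start at $x_0$.
By the girth bound they have distinct endpoints, a contradiction.
Deleting such nodes one at a time, and using $y^{1/h} \le 1 + y$ with $y = \beta(x)/\lambda^h$, we get
$$|E(K)| \le \sum_{x \in C} 2\beta(x)^{1/h} \le 2\lambda \sum_{x \in C} \left(1 + \frac{\beta(x)}{\lambda^h}\right) = 2\lambda^{1-h} Y \le \frac{16 n \lambda}{d}.$$
We kept at most $n + |E(K)|$ edges, which proves the lemma.
\end{proof}

\begin{lemma} \label{lem:medium}
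For $h \ge 1$, we can find $O(n + n\lambda/d)$ edges that $(6h+3)$-span all but $O(nd)$ of the medium edges.
\end{lemma}
\begin{proof}
A medium edge $e$ has an endpoint with $\rho > (2h+1)w(e)$ and an endpoint with $\rho < 6h \cdot w(e)$.
The values of $\rho$ at its two ends differ by at most $w(e)$, so \emph{each} endpoint $x$ satisfies
$$\frac{\rho(x)}{7h} < w(e) < \frac{\rho(x)}{2h}.$$
Split the medium edges into \emph{buckets} according to $\lfloor \log_{3/2} w(e) \rfloor$.
Since $7/2 < (3/2)^4$, each node is incident to at most five buckets.
Consider one bucket, and let $U$ be the set of endpoints of its edges.
We will keep $O(|U| + |U|\lambda/d)$ of its edges and discard at most $2d|U| + \sum_{r \in U} |B(r)|/\lambda^h$.
The lemma then follows by summing over the buckets and applying (\ref{eq:roots}).

Orient each edge $e$ of the bucket as an arc whose head $v$ satisfies $\rho(v) > (2h+1)w(e)$.
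We make two passes.

\medskip\noindent\emph{First pass.}
All arcs start out \emph{live}.
While live arcs remain, take a \emph{heaviest} live arc $e$, and let $r$ be its head.
Let $T_0$ be the set of tails of live arcs into $r$, and let
$$T_{i+1} := \{x \mid \text{there are live arcs } (x,v) \text{ and } (u,v) \text{ with } u \in T_i\}.$$
We allow $x = u$, so $T_0 \subseteq T_1 \subseteq \cdots$.
Each node of $T_h$ is joined to $r$ by at most $2h+1$ live edges, of total weight at most $(2h+1)w(e) < \rho(r)$.
Hence $T_h \subseteq B(r)$.
There are two cases.
\begin{itemize}
\item Suppose $|T_{i+1}| > \lambda |T_i|$ for all $0 \le i < h$.
Then $|T_0| \le |B(r)|/\lambda^h$.
Discard the $|T_0|$ live arcs into $r$ and declare them dead.
This happens at most once for each $r$.

\item Otherwise, choose $i < h$ with $|T_{i+1}| \le \lambda |T_i|$.
Call $T := T_i$ a \emph{core}, and record $T^+ := T_{i+1}$.
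Keep the edges from $T_0$ to $r$.
For each $p < i$ and each node of $T_{p+1} \setminus T_p$, keep two live edges joining it to $T_p$.
These are at most $2|T|$ edges, and they join each node of $T$ to $r$ by a walk of at most $2h-1$ edges.
Declare dead all live arcs with tail in $T$.
\end{itemize}
In both cases $e$ dies, so the pass terminates.
A core consists of tails of live arcs, and afterwards its nodes have no live outgoing arcs.
So the cores are disjoint, which gives $\sum_T |T| \le |U|$ and $\sum_T |T^+| \le \lambda |U|$.

\medskip\noindent\emph{Second pass.}
For $v \in U$, let $L_v$ list the tails of the arcs into $v$, with the arcs that died \emph{last} coming first and ties broken arbitrarily.
By Lemma \ref{lem:sample} with $q = d$, find $C \subseteq U$ with
$$\sum_{v \in U} |\pre(L_v)| \le 2d|U| \qquad \text{and} \qquad \sum_T |T^+ \cap C| \le \frac{2\lambda |U|}{d}.$$
For each $v$, discard the arcs from $\pre(L_v)$ to $v$.
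Keep the arc $(c(v), v)$, where $c(v)$ is the first member of $C$ in $L_v$, if there is one.
Also, for each core $T$ and each node of $(T^+ \setminus T) \cap C$, keep two edges of the bucket joining it to $T$.
The numbers of kept and discarded edges are now as promised.

Finally, let $(u,v)$ be an arc that was discarded in neither pass.
It died in a step that created a core $T \ni u$, grown from some node $r$.
Since $u \notin \pre(L_v)$, the node $c(v)$ exists, and the arc $(c(v), v)$ died in that step or later.
Both arcs were therefore live at the start of the step, so $c(v) \in T^+ \cap C$.
The kept edges thus contain a walk $u \leadsto r \leadsto c(v) \to v$ with at most $(2h-1) + (2h+1) + 1 = 4h+1$ edges.
All of them lie in the bucket, so the walk weighs at most $\frac{3}{2}(4h+1) w(u,v) \le (6h+3) w(u,v)$.
\end{proof}

\begin{lemma} \label{lem:cluster}
For all integers $d, \Delta \ge 1$ and odd $j \ge 1$, we can find a set $A$ of at most $2n/(d\Delta^{j-1})$ nodes and a set $S$ of $O(n + n\Delta^2/d)$ edges such that all but $O(nd)$ edges of $G$ are $j$-close to $A$ or $3j$-spanned by $S$.
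\end{lemma}
\begin{proof}
Write $j = 2h+1$ and $\lambda = \Delta^2$, and choose $A$ as in (\ref{eq:roots}).
If $h \ge 1$, apply Lemmas \ref{lem:short} and \ref{lem:medium}.
If $h = 0$, an edge $(u,v)$ that is not $1$-close has $u \in B(v)$ or $v \in B(u)$.
By (\ref{eq:roots}) there are at most $2nd$ such edges, so we may take $S = \emptyset$.
\end{proof}

\begin{lemma} \label{lem:slack}
For all integers $k \ge 3$ and $1 \le d \le n$, in every $n$-node graph we can find a $(2k-1)$-spanner with slack $O(nd)$ and
$O\left(n + (n/d)^{1 + 2/(k-1)}\right)$ edges.
\end{lemma}
\begin{proof}
Let $\Delta := \lceil (n/d)^{1/(k-1)} \rceil$.
Then $n \le d\Delta^{k-1}$, and it suffices to keep $O(n + n\Delta^2/d)$ edges.
Choose odd positive integers $i \le j \le i+2$ with $i + j = k-1$ if $k$ is odd, and $i + j = k-2$ if $k$ is even.
We have $3j \le 2k-1$, because $j = 1$ for $k \le 4$ and $j \le (k+1)/2$ for $k \ge 5$.

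Apply Lemma \ref{lem:cluster} to $G$ once with $i$ and once with $j$, obtaining root sets $A$ and $A'$ respectively.
These satisfy
\begin{equation} \label{eq:pairs}
|A| \cdot |A'| \le \frac{4n^2}{d^2 \Delta^{i+j-2}} \le \begin{cases} 4n\Delta^2/d & k \text{ odd,} \\ 4n\Delta^3/d & k \text{ even.} \end{cases}
\end{equation}
Keep both edge sets given by the lemma, and discard both sets of exceptions.
It remains to handle the set $E'$ of edges that are both $i$-close to $A$ and $j$-close to $A'$.
Keep a shortest path forest rooted at $A$ and another rooted at $A'$, and let $a(v)$ and $a'(v)$ be the roots of $v$ in these forests.

We use the following \emph{joining rule}.
Suppose some edges $(u,v)$ are each given a label $(x,y)$ such that the kept edges join $u$ to $x$ with weight at most $p \cdot w(u,v)$, and join $v$ to $y$ with weight at most $p' \cdot w(u,v)$.
Keep a lightest edge $(u_0, v_0)$ with each label.
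Then every labeled edge $(u,v)$ is $(2p + 2p' + 1)$-spanned, by the walk
$$u \leadsto x \leadsto u_0 \to v_0 \leadsto y \leadsto v.$$
If $k$ is odd, orient $E'$ arbitrarily and label each edge $(u,v)$ by $(a(u), a'(v))$.
The rule gives stretch $2i + 2j + 1 = 2k-1$, and by (\ref{eq:pairs}) we are done.

Now let $k$ be even.
For each node $u$, let $L_u$ list the distinct roots $a(v)$ over all edges $(u,v) \in E'$, in increasing order of the weight of the lightest such edge giving each root.
By Lemma \ref{lem:sample} with ground set $A$ and $q = \Delta$, find $C \subseteq A$ such that
$$|C| \le 2|A|/\Delta \qquad \text{and} \qquad P := \{(u,x) \mid x \in \pre(L_u)\} \ \text{ has } \ |P| \le 2n\Delta.$$
Let $c(u)$ be the first member of $C$ in $L_u$, if there is one, and keep a lightest edge $(u,u') \in E'$ with $a(u') = c(u)$.
The edges of $E'$ are of two kinds.
\begin{itemize}
\item Suppose an edge can be written as $(u,v)$ with $(u, a(v)) \notin P$.
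Then $c(u)$ exists and $w(u,u') \le w(u,v)$.
Since $(u,u')$ is $i$-close to $A$, the kept edges join $u$ to $c(u)$ with weight at most $(i+1) w(u,v)$.
Label the edge by $(c(u), a'(v))$.
The joining rule gives stretch $2(i+1) + 2j + 1 = 2k-1$, and by (\ref{eq:pairs}) it keeps at most $|C| \cdot |A'| \le 8n\Delta^2/d$ edges.

\item Every other edge $(u,v)$ has both $(u, a(v)) \in P$ and $(v, a(u)) \in P$.
Group these edges by the set $\{a(u), a(v)\}$.
A group with $z$ distinct endpoints accounts for $z$ pairs of $P$, and a pair $(u,x)$ can arise only from the group $\{a(u), x\}$.
So the values $z$ sum to at most $2n\Delta$.
A group with $z \le d/\Delta$ has at most $z^2 \le zd/\Delta$ edges, since $G$ is simple.
We discard all such groups, for a total of at most $2nd$ edges.
At most $2n\Delta^2/d$ groups remain.
Orient the edges in each one so that they share a label $(a(u), a(v))$, and apply the joining rule.
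This keeps one edge per group and gives stretch $4i + 1 \le 2k-1$. \qedhere
\end{itemize}
\end{proof}

\begin{proof} [Proof of Theorem \ref{thm:main}]
If $f \ge n$, take $H = G$.
Otherwise, we may assume for the sake of running time that $k \le \max\{3,n\}$, since lowering $k$ to this value changes the claimed bound by at most a factor of $2$.
Let
$$d := \left\lceil f^{1/2 - 1/(2k)} n^{1/k} \right\rceil \le n.$$
Then $d^k \ge n f^{(k-1)/2}$, which rearranges to $(n/d)^{2/(k-1)} \le d^2/f$.
By Lemmas \ref{lem:reduction} and \ref{lem:slack}, we can find an $f$-EFT $(2k-1)$-spanner $H$ with
\begin{align*}
|E(H)| &= O\left(fn + f \cdot (n/d)^{1 + 2/(k-1)} + nd\right)\\
&= O(fn + nd) = O\left(f^{1/2 - 1/(2k)} n^{1+1/k} + fn\right). \qedhere
\end{align*}
\end{proof}

The same proof applies to multigraphs with at most $\mu \le f$ parallel edges per node pair.
In each round of Lemma \ref{lem:reduction}, apply Lemma \ref{lem:slack} to the simple graph formed by the lightest remaining edge between each pair.
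This multiplies the slack by at most $\mu$.
Choosing $d$ with $f/\mu$ in place of $f$ then gives size $O(\mu (f/\mu)^{1/2-1/(2k)} n^{1+1/k} + fn)$.

Two parts of the question in \cite{BP19} remain open.
First, we prove the Moore form of the proposed bound, and not the bound $O(f \cdot b(n/\sqrt{f}, 2k) + fn)$ in terms of $b$ itself.
Deciding whether spanners of that size always exist would now require progress on the girth problem either way.
A proof would imply the girth conjecture for $k = 7$, as shown in \cite{BDR22}, while by Theorem \ref{thm:main} a disproof would show that the Moore bound is not uniformly tight.
Second, our spanner is not the greedy one.
Lemma \ref{lem:medium} may span an edge using heavier edges, so our argument does not show that the EFT greedy algorithm attains the bound of Theorem \ref{thm:main}.

\end{document}
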